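# The coarea formula for Lipschitz maps of Carnot–Carathéodory spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the coarea formula for every Lipschitz map from a measurable subset of an equiregular sub-Riemannian manifold to another such manifold of no larger Hausdorff dimension. In particular, Magnani's coarea inequality for maps between Carnot groups is always an equality. We also show that almost every level set has, at almost every point, a density and a unique tangent measure. This tangent measure is the Hausdorff measure on the kernel of the differential.

## 1. Introduction

### Previous results

The area formula for Lipschitz maps between Carnot groups was proved by Magnani [M1] and Pauls [Pa]. Karmanova [K] extended it to equiregular Carnot–Carathéodory spaces. The coarea formula has remained open, even for Carnot groups.

The difficulty is that level sets need not be graphs of any kind. Kozhevnikov [Ko] showed that a regular level curve of a continuously Pansu differentiable map $\mathbb H^1\to\mathbb R^2$ can have zero or infinite $\mathcal H^2$ measure. The best known results are as follows.

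- Magnani [M2] proved one inequality, the "$\le$" in Theorem A below, for Lipschitz maps between Carnot groups. Corni [C] proved a reverse inequality up to a constant for regular $C^1_H$ maps with uniformly lower Ahlfors regular level sets.
- Equality is known for real-valued Lipschitz maps on Carnot groups [M3], and for Lipschitz maps $\mathbb H^n\to\mathbb R^j$ with $j\le n$ [M4]. Julia, Nicolussi Golo and Vittone [JNV] proved it for $C^1_H$ maps whose surjective differentials have complemented kernels.
- Equality is known under extra smoothness: for sufficiently smooth contact maps of Carnot–Carathéodory spaces [KV], and for $C^{1,\alpha}_H$ maps $\mathbb H^n\to\mathbb R^{2n}$ [Ko, MST].
- In 2026 Antonelli and Young [AY] proved equality for all Lipschitz maps $\mathbb H^n\to\mathbb R^{2n}$, where the level sets are curves. They record the case $\mathbb H^n\to\mathbb R^j$, $n<j<2n$, as open.

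We prove the formula in general.

### Results

Let $M$ and $N$ be connected $C^\infty$ equiregular sub-Riemannian manifolds of Hausdorff dimensions $Q\ge P$, and put $k=Q-P$. They carry their Carnot–Carathéodory distances $d,\tilde d$ and smooth positive measures $\mu,\nu$. On a Carnot group we also allow any homogeneous left-invariant distance.

The tangent cone of $M$ at $x$ is a Carnot group $G_x$, with an induced distance $d_x$ and Haar measure $\mu_x$. For $N$ we write $\tilde G_y$ and $\nu_y$. A Lipschitz map $f$ has at almost every $x$ a differential $Df_x:G_x\to\tilde G_{f(x)}$, which is a graded homomorphism.

Throughout, $\psi$ denotes either the Hausdorff measure $\mathcal H^k$ or the spherical measure $\mathcal S^k$, with the same choice on $M$ and on $G_x$. The *coarea factor* $\mathbf C(L)$ of a graded homomorphism $L:G_x\to\tilde G_y$ is defined by
$$
\int_{\tilde G_y}\psi\big(S\cap L^{-1}(p)\big)\,d\nu_y(p)=\mathbf C(L)\,\mu_x(S)\qquad\text{for all Borel }S\subset G_x .
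$$
It is positive exactly when $L$ is onto, and Lemma 2.1 computes it. Put $C_f(x)=\mathbf C(Df_x)$.

**Theorem A.** *Let $D\subset M$ be measurable and let $f:D\to N$ be Lipschitz. For every measurable $u:D\to[0,\infty]$,*
$$
\int_N\int_{f^{-1}(y)}u\,d\psi\,d\nu(y)=\int_D u\,C_f\,d\mu .
$$

There is no hypothesis on the kernels or on the level sets. The tangent groups may vary from point to point, and $f$ need not extend to a neighbourhood of $D$. The theorem is new already for $\mathbb H^2\to\mathbb R^3$.

Our second theorem describes the level sets. Here $\theta_{x,r}$ is the exponential chart at $x$ rescaled by $r$, defined in §2.

**Theorem B.** *For $\nu$-almost every $y$ and $\psi$-almost every $x\in f^{-1}(y)$, the differential $Df_x$ exists and is onto, and*
$$
r^{-k}\,(\theta_{x,r}^{-1})_\#\big(\psi|_{f^{-1}(y)}\big)\ \rightharpoonup\ \psi|_{\ker Df_x}\qquad(r\to0).
$$

In a Carnot group, this says that almost every level set is $\mathscr P$-rectifiable in the sense of [AM], even when the kernels are not complemented.

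### Method

We smooth $f$ at scale $r$ and obtain submersions $f_r$. We then construct a flow, with the scale as time, that carries the level sets of $f_s$ to those of $f_r$. In the volume distortion of this flow, all terms linear in the deviation of $f$ from a homomorphism cancel (§5). The quadratic terms are summable over scales by a square-function estimate (§4). So the flow is nearly volume preserving, uniformly as $s\to0$, and level sets lose no measure in the limit.

The idea of using a Dorronsoro-type square function [D] in the coarea problem is due to Antonelli and Young [AY]. Such estimates were known for functions on Carnot groups with values in linear spaces [FO, R]. We prove one for manifold-valued maps on measurable sets. The smoothing is by centres of mass, as used for Carnot groups by Kleiner, Müller and Xie [KMX].

## 2. Preliminaries

### 2.1. Rescaled charts

Choose a local frame $X_1,\dots,X_n$ adapted to the flag of $M$. The fields $X=(X_1,\dots,X_{n_1})$ form an orthonormal horizontal frame, and each $X_i$ is an iterated bracket of these of length $w_i$. On a Carnot group we take the frame left-invariant. Then $Q=\sum w_i$ and
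$$[X_i,X_j]=\sum_{w_l\le w_i+w_j}c_{ij}^lX_l .$$
The numbers $c_{ij}^l(x)$ with $w_l=w_i+w_j$ are the structure constants of $G_x$.

We identify $G_x$ with $\mathbb R^n$ by exponential coordinates. Thus $\xi^{-1}=-\xi$, homomorphisms are linear, and Lebesgue measure is bi-invariant. We write $\xi\cdot\eta$ for the product, $\xi^{(1)}$ for the first layer and $|\xi|$ for the Euclidean norm. Put
$$
W=\operatorname{diag}(w_i),\qquad \delta_r=r^W,\qquad \|\xi\|=\max_i|\xi_i|^{1/w_i},
$$
$$
X_i^r=r^{w_i}X_i,\qquad \theta_{x,r}(\xi)=\exp\Big(\sum_i\xi_iX_i^r\Big)(x).
$$
On $N$ we use a frame $Y_1,\dots,Y_m$ with $m_1$ horizontal fields, and the other objects carry tildes. A linear map $\Lambda$ is *graded* if $\Lambda W=\tilde W\Lambda$. Let $\kappa$ be the larger of the two steps.

Open and closed balls in $M$ are $B(x,r)$ and $\bar B(x,r)$. Balls about $0$ in $G_x$ are $B_x(r)$ and $\bar B_x(r)$. The open $r$-neighbourhood of a set $S\subset M$ is $S^r$.

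**Convention.** Base points range over compact sets, coordinate variables such as $\xi,\eta,\zeta,p$ range over bounded sets, and $r$ is small. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on these sets and on $f$, but not on $x$ or $r$.

We use the following standard facts.

**(F1) Ball–box theorem** [NSW]. We have $d(x,\theta_{x,r}\xi)\asymp r\|\xi\|$ and $\mu(B(x,r))\asymp r^Q$. A curve with velocity $\sum a_iX_i$ and $\int|a_i|\le r^{w_i}$ for all $i$ has diameter $O(r)$.

**(F2) Nilpotent approximation.** The fields $\theta_{x,r}^*X_i^r$ are smooth in $(x,r,\xi)$ up to $r=0$, where they are the left-invariant fields of $G_x$.

To see this, let $\omega_{x,r}(\xi)$ be the matrix of the dual coframe. The structure equations show that $Z(t)=t\,\omega_{x,r}(t\xi)$ solves $Z'=\mathrm{Id}-a(t)Z$, $Z(0)=0$, where
$$a(t)_{lj}=\sum_i\xi_i\,r^{w_i+w_j-w_l}\,c_{ij}^l(\theta_{x,r}(t\xi)).$$
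This equation is smooth up to $r=0$, where it gives the Maurer–Cartan form of $G_x$.

It follows that $r^{-Q}\theta_{x,r}^*\mu\to\mu_x$ smoothly. It also follows that the maps
$$
\Gamma_{x,r}(\xi,\eta)=\theta_{x,r}^{-1}\theta_{z,r}(\eta),\qquad 
\Delta_{x,r}(\xi,\zeta)=\theta_{z,r}^{-1}\theta_{x,r}(\zeta),\qquad\text{where } z=\theta_{x,r}\xi,
$$
are smooth up to $r=0$. There they equal $\xi\cdot\eta$ and $\xi^{-1}\cdot\zeta$. With (F1) this gives
$$
r^{-1}d(\theta_{x,r}\xi,\theta_{x,r}\zeta)+r^{1/\kappa}\asymp\|\xi^{-1}\cdot\zeta\|+r^{1/\kappa}. \tag{2.1}
$$

**(F3) Convergence of distances** ([B]; for uniformity see [DM, Theorem 4.6]). We have $r^{-1}d(\theta_{x,r}\xi,\theta_{x,r}\zeta)\to d_x(\xi,\zeta)$ locally uniformly in $(x,\xi,\zeta)$.

**(F4) Poincaré inequality** [J]. For some constant $C$,
$$\inf_c\|g-c\|_{L^2(B(x,r))}\lesssim r\|Xg\|_{L^2(B(x,Cr))}.$$
Also, Lipschitz functions have bounded weak horizontal derivatives, and smooth functions are dense in the horizontal Sobolev space [GN].

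**(F5) Subelliptic estimate** [RS, Theorem 16]. For $\Omega'\Subset\Omega$,
$$\|XXg\|_{L^2(\Omega')}\lesssim\Big\|\sum_{i\le n_1}X_i^2g\Big\|_{L^2(\Omega)}+\|g\|_{L^2(\Omega)}.$$
Here $XXg$ denotes all second horizontal derivatives.

**(F6) Differentiability** ([P, M1] for groups and [V] in general; see [K, Theorem 3.1]). Let $D$ be measurable and $f:D\to N$ Lipschitz. For almost every $x\in D$ there is a graded homomorphism $Df_x$ such that
$$\tilde d\big(f(\theta_{x,1}\xi),\tilde\theta_{f(x),1}(Df_x\xi)\big)=o(\|\xi\|)\qquad\text{as }\xi\to0,\ \theta_{x,1}\xi\in D.$$
It is unique at density points of $D$.

### 2.2. Localization

Call $D$ *small* if it is compact, $D$ and $f(D)$ lie in domains of frames, and near $f(D)$ there is a smooth $\mathbb R^{m_1}$-valued map $\phi$ whose differential is invertible on the horizontal spaces. Every measurable domain is a disjoint union of countably many small sets and a null set. **Until the end of §6.2 we assume that $D$ is small.**

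Let $\rho(z)=d(z,D)$. Let $\pi$ be a Borel nearest-point projection onto $D$, and put $\bar f=f\circ\pi$. Then
$$
\tilde d(\bar f(z),\bar f(z'))\lesssim d(z,z')+\rho(z). \tag{2.2}
$$
For $x\in D$ define
$$F_{x,r}=\tilde\theta_{f(x),r}^{-1}\circ\bar f\circ\theta_{x,r}.$$
These Borel maps are uniformly bounded on bounded sets. At a density point $x$ we have $\rho(z)=o(d(x,z))$. So (F6) and (2.1) give
$$
F_{x,r}\to Df_x\quad\text{locally uniformly, for almost every }x\in D. \tag{2.3}
$$
In particular, $Df$ is measurable.

### 2.3. The measure $\psi$ and the linear case

If $\psi=\mathcal H^k$, a *test set* is a nonempty bounded closed set, and its *size* is its diameter. If $\psi=\mathcal S^k$, a test set is a closed ball, and its size is twice its radius. Let $\psi_\delta(S)$ be the infimum of $\sum\operatorname{size}(T_j)^k$ over countable covers of $S$ by test sets of size less than $\delta$, with $0^0=1$. Then $\psi=\lim_{\delta\to0}\psi_\delta$.

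By enlarging the test sets slightly, we may require that their interiors cover. Hence, for compact $S\subset D$, the function $y\mapsto\psi_\delta(S\cap f^{-1}(y))$ is upper semicontinuous. So $y\mapsto\psi(S\cap f^{-1}(y))$ is Borel. Eilenberg's inequality [F, 2.10.25] and (F1) give
$$
\int^*\psi(S\cap f^{-1}(y))\,d\nu(y)\lesssim\mu(S). \tag{2.4}
$$
This holds for any measurable $S$ on which $f$ is Lipschitz, provided $S$ and $f(S)$ are relatively compact.

**Lemma 2.1.** *Let $L:G_x\to\tilde G_y$ be a surjective graded homomorphism with kernel $K$. Then*
$$\psi(K\cap T)\le\operatorname{size}(T)^k\quad\text{for every test set }T\subset G_x. \tag{2.5}$$
*Let $\mathcal L_K$ be Lebesgue measure on the subspace $K$, and let $I(K)$ be the supremum of $\mathcal L_K(K\cap T)$ over test sets of size at most $1$. If $\mu_x=a\mathcal L^n$ and $\nu_y=\tilde a\mathcal L^m$, then*
$$
\psi|_K=\frac{\mathcal L_K}{I(K)},\qquad \mathbf C(L)=\frac{\tilde a}{a}\,\frac{\sqrt{\det LL^T}}{I(K)} .
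$$

*Proof.* The case $k=0$ is immediate, so let $k>0$. The group $K$ has homogeneous dimension $k$. Its Haar measure $\mathcal L_K$ is therefore Ahlfors $k$-regular, and $\psi|_K$ is a positive finite multiple of it.

Suppose $\psi(K\cap T)>0$, and let $O\subset K$ be nonempty, bounded and relatively open. By Vitali's theorem, almost all of $O$ is covered by disjoint sets $g_j\cdot\delta_{t_j}(K\cap T)\subset O$, with $g_j\in K$ and $t_j$ arbitrarily small. Hence
$$\psi_\delta(O)\le\sum_j t_j^k\operatorname{size}(T)^k=\psi(O)\,\frac{\operatorname{size}(T)^k}{\psi(K\cap T)} .$$
Letting $\delta\to0$ gives (2.5). By the definition of $\psi$, the constant $1$ in (2.5) cannot be lowered. This identifies $\psi|_K$.

The quotient of the density $\mu_x$ by $\nu_y$ along the fibres of $L$ is invariant under left translations, and so is $\psi$. On $K$ this quotient equals $(a/\tilde a)(\det LL^T)^{-1/2}\mathcal L_K$. The formula for $\mathbf C(L)$ follows. ∎

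The supremum defining $I(K)$ can be computed with interiors of test sets. So it is lower semicontinuous in $(x,K)$, and $C_f$ is measurable.

## 3. The upper bound

This is Magnani's inequality [M2]. We prove it in our setting.

**Proposition 3.1.** *For compact $S\subset D$,*
$$\int\psi(S\cap f^{-1}(y))\,d\nu(y)\le\int_SC_f\,d\mu .$$

*Proof.* Fix $x$ satisfying (2.3), put $L=Df_x$, and define
$$g_r(p)=r^{-k}\psi_r\big(\bar B(x,r)\cap f^{-1}(\tilde\theta_{f(x),r}\,p)\big).$$
These functions are uniformly bounded, by doubling, and have uniformly bounded supports.

Fix $p$. Cover the compact set $\bar B_x(1)\cap L^{-1}(p)$ by the interiors of finitely many test sets $T_j$ of size less than $1$. By (2.3) and (F3), for small $r$ the sets $\theta_{x,r}T_j$ cover the set in the definition of $g_r(p)$. They lie in test sets of size $(\operatorname{size}T_j+o(1))r$. Thus
$$\limsup_{r\to0}g_r(p)\le\psi(\bar B_x(1)\cap L^{-1}(p)).$$
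We have $r^{-P}\tilde\theta_{f(x),r}^*\nu\to\nu_{f(x)}$ and $r^{-Q}\mu(\bar B(x,r))\to\mu_x(\bar B_x(1))$. The reverse Fatou lemma therefore gives
$$
\limsup_{r\to0}\frac1{\mu(\bar B(x,r))}\int\psi_r\big(\bar B(x,r)\cap f^{-1}(y)\big)\,d\nu(y)\le C_f(x).
$$

We may assume that $C_f1_S$ is integrable. Fix $\delta>0$. By Lebesgue differentiation, all sufficiently small closed balls $\bar B$ about almost every point of $S$ satisfy
$$\int\psi_\delta(\bar B\cap f^{-1}(y))\,d\nu(y)\le\int_{\bar B}(C_f1_S+\delta)\,d\mu .$$
Cover almost all of $S$ by disjoint balls of this kind, inside a fixed neighbourhood of finite measure. Sum over the balls, use (2.4) for the remaining null set, and let $\delta\to0$. ∎

## 4. A square-function estimate

We approximate $F_{x,r}$ by translates of graded linear maps that are almost homomorphisms. Products are taken in $G_x$ and $\tilde G_{f(x)}$.

**Proposition 4.1.** *Fix $R\ge1$. There are $r_0>0$ and a Borel function $\beta(x,r)\ge r$ on $D\times(0,r_0)$ with*
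$$\int_D\int_0^{r_0}\beta(x,r)^2\,\frac{dr}r\,d\mu(x)<\infty \tag{4.1}$$
*and with the following property. For each $(x,r)$ there are $q\in\mathbb R^m$ and a graded linear map $\Lambda:\mathbb R^n\to\mathbb R^m$, with $|q|+|\Lambda|\lesssim1$, such that:*

*(a) $\displaystyle\int_{|\xi|\le R}|F_{x,r}(\xi)-q\cdot\Lambda\xi|\,d\xi\lesssim\beta(x,r)$;*

*(b) the polynomial map $(\xi,\eta)\mapsto\Lambda(\xi\cdot\eta)-\Lambda\xi\cdot\Lambda\eta$ has coefficients $O(\beta(x,r))$.*

*Proof.* **Step 1: definition of $\beta$.** Take open sets $D\subset\Omega'\Subset\Omega$, relatively compact in the domain of the frame. Extend $\phi\circ f$ to a Lipschitz map $U:\Omega\to\mathbb R^{m_1}$ with compact support. Let $\mathscr L$ be the Friedrichs extension of $\sum_{i\le n_1}X_i^*X_i$ on $L^2(\Omega,\mu)$. By (F4), $U$ lies in its form domain.

Put $U_r=(1+r^2\mathscr L)^{-1}U$, so that $r\mathscr LU_r=(U-U_r)/r$. By the spectral theorem, $\|U_r\|_2+\|XU_r\|_2\lesssim1$ and
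$$\int_0^\infty\|r\mathscr LU_r\|_2^2\,\frac{dr}r=\tfrac12\|XU\|_2^2 .$$
The operator $\mathscr L+\sum_{i\le n_1}X_i^2$ is a horizontal vector field. So (F5) shows that
$$h_r=r^{-1}|U-U_r|+r|XU_r|+r|XXU_r|$$
satisfies $\int_0^1\|h_r\|_{L^2(\Omega')}^2\,dr/r<\infty$. For a large constant $R'$, define
$$
\beta(x,r)^2=r^{2/\kappa}+r^{-Q}\int_{B(x,R'r)}\Big(h_r^2+\frac\rho r\Big)\,d\mu .
$$
On $B(x,R'r)$ we have $\rho\le R'r$. Also $\int_0^\infty1_{\{\rho\le R'r\}}\,\rho\,r^{-2}\,dr\le R'$ at every point. So Fubini's theorem and (F1) give (4.1).

Below we use finitely many bounded subsets of $G_x$, whose sizes depend only on $R$ and the geometry. Integrals in $\zeta$ and $\xi$ are over such sets, and $R'$ is chosen large enough for all of them. Write $F=F_{x,r}$ and $\beta=\beta(x,r)$. If $\beta>1$, take $q=0$ and $\Lambda=0$. From now on $\beta\le1$.

Put $\varrho=r^{-1}\rho\circ\theta_{x,r}$. This function is bounded, and $\int\varrho\,d\zeta\lesssim\beta^2$.

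**Step 2: the first layer.** Let $\ell(z)=(\theta_{x,1}^{-1}z)^{(1)}$. By (F2), $X\ell=\mathrm{Id}+O(r)$ on balls of radius $O(r)$ about $x$. Let $a$ be the mean of $XU_r$ over such a ball. Apply (F4) first to $XU_r$ and then to $U_r-a\ell$. This gives a constant $c$ such that the root mean square of $U-c-a\ell$, over the ball we need, is $O(r\beta)$.

We also have $U=\phi\circ\bar f+O(\rho)$ and
$$\phi(\tilde\theta_{y,r}p)=\phi(y)+r\sum_{j\le m_1}p_j\,Y_j\phi(y)+O(r^2).$$
The matrix $(Y_j\phi(y))_{j\le m_1}$ has bounded inverse. Hence there are a vector $c'$ and a linear map $b$ between the first layers such that
$$
e(\zeta):=F(\zeta)^{(1)}-c'-b\zeta^{(1)}\quad\text{satisfies}\quad\int|e|\,d\zeta\lesssim\beta. \tag{4.2}
$$
Since $F$ is bounded and $\beta\le1$, the quantities $c'$, $b$ and $e$ are bounded.

**Step 3: horizontal increments.** We claim that for bounded $\eta$ in the first layer,
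$$
\int|F(\zeta\cdot\eta)-F(\zeta)\cdot b\eta|\,d\zeta\lesssim\beta. \tag{4.3}
$$
Fix $\zeta$. For $0\le t\le1$ put $\zeta_t=\zeta\cdot t\eta$, and let
$$H=r^{1/\kappa}+\Big(\int_0^1\varrho(\zeta_t)\,dt\Big)^{1/2}\lesssim1 .$$
By (2.1), $|\varrho(\zeta_t)-\varrho(\zeta_{t'})|\lesssim|t-t'|+r^{1/\kappa}$. Averaging in $t'$ over an interval of length $\min(H,1)$ containing $t$ gives $\varrho(\zeta_t)\lesssim H$. By (2.1) and (2.2), the path $\gamma(t)=F(\zeta_t)$ therefore satisfies
$$\|\gamma(t)^{-1}\cdot\gamma(t')\|\lesssim|t-t'|+H .$$

Divide $[0,1]$ into $\lceil1/H\rceil$ equal intervals. Let $\hat\gamma$ interpolate $\gamma$ at their endpoints by left translates of one-parameter subgroups. Then $\hat\gamma=\gamma+O(H)$. Each increment has first layer $O(H)$ and higher layers $O(H^2)$. So the left logarithmic derivative $\hat\gamma^{-1}\hat\gamma'$ has bounded first layer, and its higher layers are $O(H)$.

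Define the first-layer path
$$\hat e(t)=\hat\gamma(t)^{(1)}-\hat\gamma(0)^{(1)}-t\,b\eta=e(\zeta_t)-e(\zeta_0)+O(H).$$
Then $\hat e'$ is bounded and $\hat\gamma^{-1}\hat\gamma'=b\eta+\hat e'+O(H)$. Put $g=\hat\gamma\cdot(-\hat e)$. By the product rule for logarithmic derivatives,
$$
g^{-1}g'=\operatorname{Ad}_{\hat e}(\hat\gamma^{-1}\hat\gamma')-\hat e'+O(|\hat e|)=b\eta+O(H+|\hat e|).
$$
Since $g(0)=F(\zeta)$, Gronwall's inequality gives $g(1)=F(\zeta)\cdot b\eta+O(H+\int_0^1|\hat e|)$. Also $F(\zeta\cdot\eta)=g(1)+O(|\hat e(1)|)$. Thus
$$
|F(\zeta\cdot\eta)-F(\zeta)\cdot b\eta|\lesssim H+|e(\zeta_0)|+|e(\zeta_1)|+\int_0^1|e(\zeta_t)|\,dt .
$$
Now integrate in $\zeta$. Right translations preserve Lebesgue measure, so (4.2) bounds the terms with $e$. Cauchy–Schwarz gives $\int H\,d\zeta\lesssim\beta$. This proves (4.3).

**Step 4: all increments.** Let $\mathbb F$ be the free Carnot group of rank $n_1$ and step $\kappa$. Let $\mathsf p:\mathbb F\to G_x$ and $\mathsf b:\mathbb F\to\tilde G_{f(x)}$ be the graded homomorphisms that equal the identity and $b$, respectively, on the first layer.

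Each element $g$ of a bounded subset of $\mathbb F$ is a product of boundedly many bounded horizontal elements [FS, Lemma 1.40]. Multiplication is Lipschitz on bounded sets for the Euclidean norm. So iterating (4.3) gives
$$
\int|F(\zeta\cdot\mathsf pg)-F(\zeta)\cdot\mathsf bg|\,d\zeta\lesssim\beta. \tag{4.4}
$$
Taking $g\in\ker\mathsf p$ shows that the restriction of the linear map $\mathsf b$ to $\ker\mathsf p$ has norm $O(\beta)$.

The map $\mathsf p$ is onto and depends continuously on $x$. Its right inverse $\mathsf p^+=\mathsf p^T(\mathsf p\mathsf p^T)^{-1}$ is therefore bounded, and it is graded. Put $\Lambda=\mathsf b\mathsf p^+$. Then $\mathsf b-\Lambda\mathsf p=\mathsf b(\mathrm{Id}-\mathsf p^+\mathsf p)=O(\beta)$. Assertion (b) follows from the identity
$$\Lambda(\xi\cdot\eta)-\Lambda\xi\cdot\Lambda\eta=(\Lambda\mathsf p-\mathsf b)(\mathsf p^+\xi\cdot\mathsf p^+\eta).$$

Finally take $g=\mathsf p^+\xi$ in (4.4) and integrate in $\xi$. By Fubini's theorem, some $\zeta$ with $|\zeta|\le1$ satisfies
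$$\int|F(\zeta\cdot\xi)-F(\zeta)\cdot\Lambda\xi|\,d\xi\lesssim\beta .$$
Replace $\xi$ by $\zeta^{-1}\cdot\xi$ and use (b). This gives (a) with $q=F(\zeta)\cdot\Lambda(\zeta^{-1})$. ∎

## 5. Smoothing and the flow between scales

Fix $R_0$ such that $B(x,3r)\subset\theta_{x,r}\{|\xi|<R_0\}$ for $x\in D$ and small $r$. Then fix $R$ such that $|\Gamma_{x,r}(\xi,\delta_\tau\eta)|<R$ whenever $|\xi|\le R_0$, $|\eta|\le1$, $\frac12\le\tau\le2$ and $r\ge0$ is small. Let $\beta$ be given by Proposition 4.1 for this $R$.

Call a compact set $E\subset D$ *good* if the following hold.

- **(G1)** $L_x:=Df_x$ exists and is onto for all $x\in E$, and both $L_x$ and $C_f(x)$ are continuous on $E$.
- **(G2)** The convergence (2.3) holds uniformly for $x\in E$.
- **(G3)** $\sup_{x\in E}\int_0^r\beta(x,t)^2\,dt/t\to0$ as $r\to0$.

By (4.1) and the theorems of Lusin and Egorov, every measurable subset of $\{C_f>0\}$ is a disjoint union of countably many good sets and a null set. For (G2) it suffices to apply Egorov's theorem along $r=2^{-j}$, because $F_{x,\tau r}=\tilde\delta_{1/\tau}F_{x,r}\delta_\tau$.

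Fix a good set $E$. Constants may now depend on $E$. The symbol $o(1)$ refers to $r\to0$ and is uniform in $x\in E$.

### 5.1. Smoothing

Fix an even function $\chi\ge0$ in $C_c^\infty(\{|\eta|<1\})$ with integral $1$. For $z\in E^{3r}$ consider the following equation for $y\in N$:
$$
\int\chi(\eta)\,\tilde\theta_{y,r}^{-1}\big(\bar f(\theta_{z,r}\eta)\big)\,d\eta=0. \tag{5.1}
$$

**Lemma 5.1.** *For small $r$ and $z\in E^{3r}$, equation (5.1) has exactly one solution $y=f_r(z)$ with $\tilde d(y,\bar f(z))\le r$. It is smooth in $(z,r)$. Define a matrix $A(z,r)$ and a vector $v(z,r)$ by*
$$df_r(X_i^r)=\sum_aA_{ai}Y_a^r,\qquad r\partial_rf_r=\sum_av_aY_a^r .$$
*Let $x\in E$, and let $\Lambda$ be the map that Proposition 4.1 assigns to $(x,r)$. Then on $B(x,3r)$,*
$$A=L_x+o(1),\qquad v=o(1), \tag{5.2}$$
$$|A-\Lambda|+\sum_{i=1}^n|X_i^rA|+|v|\lesssim\beta(x,r). \tag{5.3}$$
*Moreover, $\tilde\theta_{f(x),r}^{-1}\circ f_r\circ\theta_{x,r}=L_x+o(1)$ in $C^1$ on $\theta_{x,r}^{-1}B(x,3r)$.*

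*Proof.* Fix $x\in E$ and $r$. Write $z=\theta_{x,r}\xi$ and $y=\tilde\theta_{f(x),r}p$, where $|\xi|\le R_0$. Dilations are linear. So for $\frac12\le\tau\le2$, equation (5.1) at scale $\tau r$ is equivalent to
$$
\mathcal T(\tau,\xi,p):=\int\chi(\eta)\,\tilde\Delta_{f(x),r}\Big(p,\,F_{x,r}\big(\Gamma_{x,r}(\xi,\delta_\tau\eta)\big)\Big)\,d\eta=0 .
$$
Substituting $\zeta=\Gamma_{x,r}(\xi,\delta_\tau\eta)$ gives
$$\mathcal T=\int\mathcal K_{x,r}(\tau,\xi,\zeta)\,\tilde\Delta_{f(x),r}(p,F_{x,r}(\zeta))\,d\zeta .$$
The kernel $\mathcal K$ is supported in $|\zeta|\le R$ and is smooth up to $r=0$. Derivatives in $(\tau,\xi,p)$ never fall on $F_{x,r}$, so $\mathcal T$ is smooth.

For a comparison map $F_*$ with $|F_*|\lesssim1$ on $\{|\zeta|\le R\}$, put
$$\mathcal T_0[F_*](\tau,\xi,p)=\int\chi(\eta)\;p^{-1}\cdot F_*(\xi\cdot\delta_\tau\eta)\,d\eta .$$
The kernel representation shows that for every $j$,
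$$
\|\mathcal T-\mathcal T_0[F_*]\|_{C^j}\lesssim_j r+\|F_{x,r}-F_*\|_{L^1(|\zeta|\le R)} . \tag{5.4}
$$

First take $F_*=L_x$. By (G2), the right side of (5.4) is $o(1)$. Each layer of $\mathcal T_0[L_x]$ is minus the same layer of $p$ plus a polynomial in the lower layers of $p$. Thus $p\mapsto\mathcal T_0[L_x]$ is a diffeomorphism of $\mathbb R^m$ with polynomial inverse. Its zero is $p=L_x\xi$, because $L_x$ is a homomorphism and $\chi$ is even.

Consequently, for small $r$, the map $p\mapsto\mathcal T$ is an embedding on any prescribed ball. Its inverse $\mathcal T^{-1}(\tau,\xi,\cdot)$ is defined on any prescribed ball, and there it is $o(1)$-close in $C^3$ to the inverse of $\mathcal T_0[L_x]$. In particular,
$$\hat F(\tau,\xi):=\mathcal T^{-1}(\tau,\xi,0)=L_x\xi+o(1)\quad\text{in }C^3.$$
By (G2) and (2.1), the corresponding point $y$ is at distance $o(r)$ from $\bar f(z)$. This proves existence, uniqueness and smoothness. It also shows that $\hat F(\tau,\xi)=\tilde\theta_{f(x),r}^{-1}f_{\tau r}(\theta_{x,r}\xi)$, which gives the last assertion of the lemma.

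At $\tau=1$, in terms of the coframe matrices of (F2),
$$
A=\tilde\omega_{f(x),r}(\hat F)\,\partial_\xi\hat F\,\omega_{x,r}(\xi)^{-1},\qquad v=\tilde\omega_{f(x),r}(\hat F)\,\partial_\tau\hat F . \tag{5.5}
$$
This gives (5.2).

Next take $F_*=q\cdot\Lambda$. Then the right side of (5.4) is $O(\beta)$. By Proposition 4.1(b) and the evenness of $\chi$,
$$\mathcal T_0[F_*](\tau,\xi,q\cdot\Lambda\xi)=\int\chi(\eta)\,(\Lambda\xi)^{-1}\cdot\Lambda(\xi\cdot\delta_\tau\eta)\,d\eta=O(\beta)\quad\text{in }C^2 .$$
Hence $\mathcal E(\tau,\xi):=\mathcal T(\tau,\xi,q\cdot\Lambda\xi)$ is $O(\beta)$ in $C^2$. Since $\mathcal T^{-1}$ is bounded in $C^3$,
$$\hat F-q\cdot\Lambda\xi=\mathcal T^{-1}(\tau,\xi,0)-\mathcal T^{-1}(\tau,\xi,\mathcal E)=O(\beta)\quad\text{in }C^2 .$$

In (5.5) we may therefore replace $\hat F$ by $q\cdot\Lambda\xi$, and the coframes by their values at $r=0$. The error is $O(\beta)$ in $C^1$. After these replacements $v$ becomes $0$, and $A$ becomes
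$$\partial_\eta\big|_{\eta=0}\big[(\Lambda\xi)^{-1}\cdot\Lambda(\xi\cdot\eta)\big].$$
By Proposition 4.1(b), this is $\Lambda+O(\beta)$ in $C^1$. This proves (5.3). ∎

### 5.2. The flow

**Proposition 5.2.** *There are $r_1>0$ and a nondecreasing function $\varepsilon:(0,r_1]\to(0,\frac12)$ with $\varepsilon(0+)=0$ for which the following holds. For $0<s\le r\le r_1$ there are smooth open embeddings $\Phi_{r,s}:E^s\to E^{2r}$ such that:*

1. *$f_r\circ\Phi_{r,s}=f_s$;*
2. *$d(\Phi_{r,s}(z),z)\le\varepsilon(r)\,r$;*
3. *$|\log\operatorname{Jac}_\mu\Phi_{r,s}|\le\varepsilon(r)$;*
4. *if $s\le s'\le r$ and $\Phi_{r,s}(z)=\Phi_{r,s'}(z')$, then $z'=\Phi_{s',s}(z)$.*

The point is that the bound in (3) does not depend on $s$.

*Proof.* By (G1) and (5.2), $A$ stays in a compact set of surjective matrices. Put
$$\partial=r\partial_r,\qquad A^+=A^T(AA^T)^{-1},\qquad J=\sqrt{\det AA^T},\qquad V=-\sum_i(A^+v)_iX_i^r .$$
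Define $\Phi_{r,s}(z)=\gamma(r)$, where $\partial\gamma=V(\gamma,r)$ and $\gamma(s)=z$. Since $AA^+v=v$, the point $f_r(\gamma(r))$ does not depend on $r$.

Let $z\in B(x,s)$ with $x\in E$. As long as $\gamma(t)\in B(x,3t)$, (5.2) shows that $d\gamma/dt=\sum a_iX_i$ with $|a_i(t)|\le o(1)\,t^{w_i-1}$. Hence $\int_s^r|a_i|\,dt\le o(1)\,r^{w_i}$. By (F1), $d(\gamma(r),z)=o(r)$, uniformly in $s$. By continuation, the solution exists up to a fixed time $r_1$ and satisfies $\gamma(t)\in B(x,2t)$. This proves (1) and (2). Uniqueness and smooth dependence for ODEs give (4) and the embedding property.

To prove (3), we show that on $B(x,3r)$
$$
(\partial+V)\log J+\operatorname{div}_\mu V=O(\beta(x,r)^2). \tag{5.6}
$$

Let $\vartheta^a$ be the pullback under $(z,r)\mapsto f_r(z)$ of the coframe dual to $(Y_a)$. Then
$$\vartheta^a(X_i^r)=r^{\tilde w_a}A_{ai},\qquad\vartheta^a(\partial)=r^{\tilde w_a}v_a,\qquad[\partial,X_i^r]=w_iX_i^r .$$
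Evaluate the structure equation $d\vartheta^a=-\frac12\sum\tilde c_{bc}^{\,a}\,\vartheta^b\wedge\vartheta^c$ on the pair $(\partial,X_i^r)$. The result is
$$
\partial A=\nabla v+AW-\tilde WA-\Sigma A,
$$
where
$$(\nabla v)_{ai}=X_i^rv_a,\qquad\Sigma_{ac}=\sum_br^{\tilde w_b+\tilde w_c-\tilde w_a}\,\tilde c_{bc}^{\,a}\,v_b .$$
The diagonal entries of $\Sigma$ carry a positive power of $r$, so $\operatorname{tr}\Sigma=O(r|v|)=O(\beta^2)$. Since $\partial\log J=\operatorname{tr}((\partial A)A^+)$ and $\operatorname{tr}\tilde W=P$, we get
$$
\partial\log J=\operatorname{tr}(A^+\nabla v)+\operatorname{tr}(WA^+A)-P+O(\beta^2).
$$
By (5.3), and because $\operatorname{div}_\mu X_i^r=O(r)$,
$$
\operatorname{div}_\mu V=-\operatorname{tr}(A^+\nabla v)+O(\beta^2),\qquad V\log J=O(\beta^2).
$$
The terms containing $\nabla v$ cancel. It remains to show that
$$\operatorname{tr}(WA^+A)=P+O(\beta^2). \tag{5.7}$$

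Let $A_0$ be the graded part of $A$, obtained by setting to zero the entries with $\tilde w_a\ne w_i$. Since $\Lambda$ and $L_x$ are graded, $|A-A_0|\lesssim\beta$ and $A_0=L_x+o(1)$. The orthogonal projection $\Pi(A)=A^+A$ is thus a smooth function of $A$, with uniform bounds, along the segment from $A_0$ to $A$.

From $A_0W=\tilde WA_0$ we see that $\Pi_0=\Pi(A_0)$ commutes with $W$, and that $\operatorname{tr}(W\Pi_0)=\operatorname{tr}\tilde W=P$. Differentiating $\Pi^2=\Pi$ shows that every first derivative $\dot\Pi$ at $A_0$ satisfies
$$\dot\Pi=\Pi_0\dot\Pi(\mathrm{Id}-\Pi_0)+(\mathrm{Id}-\Pi_0)\dot\Pi\,\Pi_0 .$$
Since $W$ commutes with $\Pi_0$, this gives $\operatorname{tr}(W\dot\Pi)=0$. Taylor's formula now proves (5.7), and hence (5.6).

Finally integrate (5.6) along $\gamma$. The same base point $x$ serves at all times. By Liouville's formula,
$$
\Big|\log\operatorname{Jac}_\mu\Phi_{r,s}(z)+\log\frac{J(\gamma(r),r)}{J(z,s)}\Big|\lesssim\int_0^r\beta(x,t)^2\,\frac{dt}t .
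$$
The right side is $o(1)$ by (G3). By (5.2), both values of $J$ equal $\sqrt{\det L_xL_x^T}+o(1)$. This proves (3). ∎

## 6. Proof of Theorem A

We keep the good set $E$. Write $E_y=E\cap f^{-1}(y)$ and $\psi^x=\psi|_{\ker L_x}$.

### 6.1. Measures on the smooth level sets

Extend $C_f|_E$ to a positive continuous function $\bar C$ on $M$. The map $f_r:E^{3r}\to N$ is a submersion. For every $y$, let $\lambda_y^r$ be the smooth measure on $f_r^{-1}(y)$ obtained as the quotient of the density $\bar C\mu$ by $\nu$. Then
$$
\bar C\mu|_{E^{3r}}=\int_N\lambda_y^r\,d\nu(y). \tag{6.1}
$$
The map $\Phi_{r,s}$ preserves levels. So its Jacobian along a level set, for these measures, equals its Jacobian for $\bar C\mu$. After enlarging $\varepsilon$ and decreasing $r_1$, Proposition 5.2 gives
$$
e^{-\varepsilon(r)}\lambda_y^s(S)\le\lambda_y^r(\Phi_{r,s}S)\le e^{\varepsilon(r)}\lambda_y^s(S) \tag{6.2}
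$$
for every $y$ and every Borel set $S\subset E^s$.

If $x_j\to x$ in $E$ and $r_j\to0$, then
$$
r_j^{-k}(\theta_{x_j,r_j}^{-1})_\#\lambda_{f(x_j)}^{r_j}\rightharpoonup\psi^x\quad\text{on }B_x(3). \tag{6.3}
$$
Indeed, the left side is the quotient of $r_j^{-Q}\theta_{x_j,r_j}^*(\bar C\mu)$ by $r_j^{-P}\tilde\theta_{f(x_j),r_j}^*\nu$ on the zero set of the rescaled map $f_{r_j}$. These densities converge locally uniformly to $\mathbf C(L_x)\mu_x$ and $\nu_{f(x)}$. By Lemma 5.1, the rescaled maps converge in $C^1$ to the submersion $L_x$. The limiting quotient is $\psi^x$, by the definition of $\mathbf C(L_x)$.

It follows that, uniformly over $x\in E$ and test sets $T\ni x$ of size at most $r$,
$$
\lambda_{f(x)}^r\big(T^{2\varepsilon(r)r}\big)\le(1+o(1))\,r^k. \tag{6.4}
$$
To see this, take any sequence of such triples $(x_j,T_j,r_j)$ with $r_j\to0$. Pass to a subsequence along which $x_j\to x$ and the closures of the rescaled neighbourhoods converge in Hausdorff distance to a compact set $T_\infty$. By (F3), $T_\infty$ lies in $\bar B_x(1)$ and in a test set of size at most $1$. By (6.3) and (2.5), the upper limit of the left side of (6.4), divided by $r_j^k$, is at most $\psi^x(T_\infty)\le1$.

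### 6.2. Passing to the limit

Put
$$m(y)=\limsup_{j\to\infty}\lambda_y^{1/j}(E^{1/j}).$$
By (6.2), $\lambda_y^s(E^s)\le2\lambda_y^{r_1}(E^{2r_1})$ for all $s\le r_1$. By (6.1), the right side is integrable in $y$. The reverse Fatou lemma and (6.1) give
$$
\int m(y)\,d\nu(y)\ge\lim_{s\to0}\int_{E^s}\bar C\,d\mu=\int_EC_f\,d\mu. \tag{6.5}
$$

Fix $y$ with $m(y)<\infty$. Choose a subsequence of $s=1/j$ that realizes the upper limit and along which $\lambda_y^s|_{E^s}$ converges weakly to a measure $\lambda_y$. The supports lie in a fixed compact set, so $\lambda_y$ has mass $m(y)$. It is supported in $E_y$, because $\tilde d(f_s(z),f(x))\lesssim s$ for $x\in E$ and $z\in B(x,s)$.

Let $T$ be a Borel set and let $r\le r_1$. By (6.2) and Proposition 5.2(2),
$$
\lambda_y(T)\le\liminf_s\lambda_y^s\big(E^s\cap T^{\varepsilon(r)r}\big)\le e^{\varepsilon(r)}\lambda_y^r\big(T^{2\varepsilon(r)r}\big), \tag{6.6}
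$$
where $s$ runs along the chosen subsequence.

Now let $T$ be a test set of size at most $r$. If $T$ misses $E_y$, then $\lambda_y(T)=0$. Otherwise (6.4) and (6.6) give $\lambda_y(T)\le(1+o(1))r^k$. Apply this with $r=\operatorname{size}T$, or let $r\to0$ if the size is zero. Summing over fine covers, we obtain
$$\lambda_y\le\psi|_{E_y}.$$
In particular, $m(y)\le\psi(E_y)$. Together with (6.5) and Proposition 3.1, this gives
$$
\int_EC_f\,d\mu\le\int m(y)\,d\nu(y)\le\int\psi(E_y)\,d\nu(y)\le\int_EC_f\,d\mu<\infty .
$$
So the coarea formula holds for $u=1_E$. Moreover,
$$
\lambda_y=\psi|_{E_y}\quad\text{for almost every }y. \tag{6.7}
$$

### 6.3. Conclusion

Now let $D$ be any measurable set, and let $S\subset D$ be measurable. Restricting $f$ to a small set does not change its differential at almost every point of that set. We can therefore write $S$ as a countable disjoint union of sets of three kinds:

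- good subsets of small sets;
- small sets on which $C_f=0$;
- null sets that are relatively compact and have relatively compact images.

The formula holds for the first kind by §6.2, for the second by Proposition 3.1, and for the third by (2.4). Summing proves Theorem A for $u=1_S$.

The same decomposition shows that $S\cap f^{-1}(y)$ is $\psi$-measurable for almost every $y$, and that its measure is a measurable function of $y$. Monotone convergence gives the theorem for all $u$. ∎

## 7. Proof of Theorem B

The statement is local. So we may assume that $D$ and $f(D)$ are relatively compact in domains of frames. By (2.4) and §6.3, almost every level set has finite measure and is the union of a $\psi$-null set and countably many sets $E_y$ with $E$ good.

At $\psi$-almost every point of $E_y$, the set $f^{-1}(y)\setminus E_y$ has $k$-density zero [F, 2.10.19(4)]. It therefore suffices to fix a good set $E$ and a value $y$ satisfying (6.7), and to find the blow-ups of $\lambda_y$.

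Put $\alpha(x)=\psi^x(\bar B_x(1))$. By homogeneity, $\psi^x(B_x(t))=\psi^x(\bar B_x(t))=\alpha(x)t^k$. A test set of size at most $1$ that meets $\ker L_x$ lies in a closed unit ball centred on $\ker L_x$. So Lemma 2.1 gives $\alpha(x)\ge1$.

Let $x\in E_y$. By (6.6) and (6.3), the measures $r^{-k}(\theta_{x,r}^{-1})_\#\lambda_y$ are bounded on $B_x(2)$. Every weak limit of them there is at most $\psi^x$. In particular,
$$\limsup_{t\to0}t^{-k}\lambda_y(\bar B(x,t))\le\alpha(x). \tag{7.1}$$
We will show that for $\lambda_y$-almost every $x$,
$$\liminf_{t\to0}t^{-k}\lambda_y(\bar B(x,t))\ge\alpha(x). \tag{7.2}$$
Then every weak limit has the same mass as $\psi^x$ on $\bar B_x(1)$, and so equals $\psi^x$ there. Rescaling gives convergence on all of $G_x$, which is the theorem.

**A packing bound.** Fix $r\le r_1$ and write $\varepsilon=\varepsilon(r)$. Let $\bar B(x_i,t_i)$ be disjoint balls with $x_i\in E_y$ and $t_i\le r$. Put $B_i'=B(x_i,(1-\varepsilon)t_i)$. By Proposition 5.2(2), the sets $\Phi_{r,t_i}(B_i')$ lie in $E^r$.

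These sets are also disjoint. Suppose that $t_i\le t_j$, and that $z\in B_i'$ and $z'\in B_j'$ have the same image. By Proposition 5.2(4) and (2), $d(z,z')\le\varepsilon t_j$. So $z\in B(x_j,t_j)$, which forces $i=j$. Hence (6.2) gives
$$
\sum_i\lambda_y^{t_i}(B_i')\le e^\varepsilon\lambda_y^r(E^r). \tag{7.3}
$$

**Proof of (7.2).** Suppose that (7.2) fails on a set of positive measure. Then there are $\sigma\in(0,1)$ and a compact set $Z\subset E_y$ with $\lambda_y(Z)>0$ on which the lower limit is less than $\sigma\alpha(x)$.

Take $r=1/j$ small. Consider the closed balls $\bar B(x,t)$, with $x\in E_y$ and $t\le r$, that satisfy the following conditions:

- $\lambda_y^t(B(x,(1-\varepsilon)t))\ge(1-\varepsilon)^{k+1}\alpha(x)t^k$;
- if $x\in Z$, then $\lambda_y(\bar B(x,t))\le\sigma\alpha(x)t^k$;
- if $x\notin Z$, then the ball misses $Z$ and $\lambda_y(\bar B(x,t))\le(1+\varepsilon)\alpha(x)t^k$.

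By (6.3) and (7.1), these balls form a fine cover of $E_y$. By (7.3), every disjoint subfamily satisfies
$$
\sum_it_i^k\le\sum_i\alpha(x_i)t_i^k\le(1-\varepsilon)^{-k-1}e^\varepsilon\lambda_y^r(E^r)<\infty. \tag{7.4}
$$
The $5r$-covering lemma gives a disjoint subfamily such that, for every $l$,
$$E_y\setminus\bigcup_{i\le l}\bar B(x_i,t_i)\subset\bigcup_{i>l}\bar B(x_i,5t_i).$$
By (7.4), this subfamily covers $\psi$-almost all of $E_y$. Only its balls centred in $Z$ meet $Z$. The second and third conditions therefore give
$$
\sum_i\alpha(x_i)t_i^k\ge\frac{m(y)}{1+\varepsilon}+(\sigma^{-1}-1)\lambda_y(Z).
$$
Compare this with (7.4) and let $j\to\infty$. We obtain
$$m(y)\ge m(y)+(\sigma^{-1}-1)\lambda_y(Z),$$
which is a contradiction. This proves (7.2) and Theorem B. ∎
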